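\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[margin=1.2in]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\e}{\varepsilon}
\newcommand{\bU}{\mathbf U}
\newcommand{\bP}{\mathbf P}
\newcommand{\sv}{\mathsf v}
\newcommand{\sr}{\mathsf r}
\newcommand{\st}{\mathsf t}
\newcommand{\cG}{\mathcal G}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dep}{depth}

\title{A shape theorem and a global flow limit for random growth with memory}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

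\begin{abstract}
We study a reflecting Brownian motion that enlarges its domain in $\R^d$, $d\geq2$, by attaching a ball of radius $\e$ around its position at Poisson times. This is a continuum once-reinforced walk: the interface is not smoothed, and no drift pulls the particle back. Let $\delta$ be the boundary local time spent per growth event. We prove that the domain converges to an eikonal flow whose speed is a first-passage constant. If $\delta\geq\e|\log\e|^{C}$, this holds up to the first critical value of the distance function, hence at all times for star-shaped initial data. This condition is optimal up to the power of the logarithm. If $\delta\geq\e^{1/2}|\log\e|^{C}$, it holds through all changes of topology. We also start from one ball and let the Poisson rate decay like a power of $\log t$. With high probability, the domain is then asymptotic to a ball of explicit radius $t^{1/(d+1)+o(1)}$, and the particle is recurrent in every dimension.
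\end{abstract}

\maketitle

\section{Introduction}
In many growth models, a set is enlarged at the places where a diffusing particle meets its boundary. When each step uses a fresh particle from a fixed source, one obtains internal diffusion limited aggregation, whose limit shape is a ball \cite{LBG}. When a single particle is kept throughout, the model has memory, because the particle continues from the place it has just modified. There are two standard examples. For the walk excited towards the origin, which is pulled back by a drift, shape theorems were proved very recently \cite{BNPS,Ng,Si}. The once-reinforced random walk (ORRW) of Davis \cite{Da} has no such drift. It is only reluctant to leave its range.

For strong reinforcement, the ORRW on $\Z^d$ is predicted to be recurrent, even for $d\geq3$, and to fill out a deterministic shape with radius of order $t^{1/(d+1)}$; see \cite{Be,Ko}. Bou-Rabee and Peres \cite{BP} proved the corresponding lower bound on the size of the range. Recurrence and a shape theorem are known on the product of $\Z$ with a finite graph \cite{KSS}. For weak reinforcement and $d\geq6$, the walk is transient \cite{EK}. The matching upper bound, the limit shape and recurrence all say that reinforcement confines the walker, and they are open for $d\geq2$.

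Continuum versions were introduced in order to approach these problems by averaging. Dembo, Groisman, Huang and Sidoravicius \cite{DGHS} treat star-shaped domains, and they move the particle back by a macroscopic distance after each growth event. Dembo and Yang \cite{DY} remove both restrictions. Their particle is a reflecting Brownian motion, a bump is added after every $\delta$ units of boundary local time, and $\delta$ may be small. We take up three issues that remain after \cite{DY}.
\begin{enumerate}
\item The model in \cite{DY} is motivated by attaching small balls. In the theorems, however, each bump is spread out by a fixed smooth kernel. Thus the interface stays smooth, and a bump barely changes the geometry near the particle. For the ORRW, the interface is rough and each step changes that geometry by order one.
\item The limit in \cite{DY} is obtained only until a parameterization of the interface degenerates.
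\item The limit concerns a bounded interval of macroscopic time. It gives no growth exponent, long-time shape or recurrence.
\end{enumerate}

We study the model with small balls directly. A Brownian particle reflects in the current set, and whenever an independent Poisson clock rings, the ball of radius $\e$ around the particle is added to the set. Theorem \ref{thm:flow} identifies the scaling limit as motion in the normal direction, continued past its singularities. Together with Proposition \ref{prop:converse}, it locates the onset of averaging at $\delta=\e$, up to logarithms. Theorem \ref{thm:shape} gives a shape theorem with the predicted exponent $1/(d+1)$, as well as recurrence, in all dimensions. To our knowledge, it is the first result in dimension $d\geq3$ where reinforcement of the once-reinforced type confines a particle to a limit shape. It needs a reinforcement that is polylogarithmic in the size of the set. It therefore falls short of the lattice conjecture with fixed reinforcement; see Section \ref{sec:long}.

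\subsection{Notation}
Throughout, $d\geq2$. Balls $B(x,r)$ are open, $|A|$ is Lebesgue measure, $\omega_d=|B(0,1)|$, and $f_A$ is the average of $f$ over $A$. We set $A^{+r}=\{x:\dist(x,A)<r\}$ for $r>0$, and $A^{+r}=A$ for $r\leq0$. The constants $C,c>0$ depend only on $d$ and may change from line to line. We write $a\lesssim b$ for $a\leq Cb$.

\section{Main results}\label{sec:main}
\subsection{The macroscopic flow}
The speed of the flow comes from first-passage percolation. Take a Poisson process of unit intensity on $\R^d\times(0,\infty)$, and regard $(y,\xi)$ as a point $y$ with weight $\xi$. An \emph{$r$-path} from $x$ to $x'$ is a sequence of distinct Poisson points $y_1,\dots,y_m$ such that consecutive terms of $x,y_1,\dots,y_m,x'$ are at distance less than $r$. Let $T_r(x,x')$ be the infimum of the total weight of such paths. By Lemma \ref{lem:fpp}, there is $\sv=\sv(d)\in(0,\infty)$ such that $T_1(0,x)/|x|\to1/\sv$ in probability. This is the speed of Deijfen's growth model \cite{De} with unit radii.

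Fix a bounded, connected, open set $\bU\subseteq\R^d$ with smooth boundary. The limiting flow is
\begin{equation}\label{eq:flow}
t\mapsto\bU^{+\sr(t)},\qquad\text{where}\qquad\int_0^{\sr(t)}|\bU^{+s}|\,ds=\sv t.
\end{equation}
In words, the interface moves in the normal direction, with speed $\sv$ divided by the current volume. Formula \eqref{eq:flow} makes sense for all $t\geq0$, although the interface may develop creases and change topology.

\begin{definition}
A point $y\notin\overline\bU$ is \emph{critical} if it lies in the convex hull of its nearest points in $\overline\bU$. Let $r_{\rm crit}\in(0,\infty]$ be the infimum of $\dist(y,\bU)$ over the critical points.
\end{definition}

Critical points are the places where fronts meet head on or a cavity closes. Star-shaped sets have none (Section \ref{sec:examples}).

\subsection{The microscopic random growth model}
\begin{definition}\label{def:model}
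Fix a radius $\e>0$ and a positive, non-increasing, $C^1$ rate $\lambda(\cdot)$ with $\int_0^\infty\lambda=\infty$. Let $U(0)$ be a bounded, connected, open set with smooth boundary, and let $X(0)\in U(0)$ be arbitrary. Take a Poisson clock of intensity $\lambda(t)\,dt$. Between its rings, $U$ is constant and $X$ is a normally reflecting Brownian motion in $U$ with generator $\Delta$. At a ring at time $t$, we set
\[
U(t)=U(t-)\cup B(X(t),\e),
\]
and the particle continues from $X(t)$. We call $X(t)$ the position of the ring.
\end{definition}

The process is well defined by Lemma \ref{lem:rbm}. For the scaling limit, take $U(0)=\bU$ and the constant rate $(\e\delta)^{-1}$, where $\delta=\delta(\e)>0$, and set
\[
\bU^\e(t):=U(\delta\e^{-d}t).
\]
A ring changes the set only if the particle is within $\e$ of the boundary. The time spent there, divided by $\e$, is the boundary local time at resolution $\e$. On average, $\delta$ units of it pass between growth events. So $\delta$ has the same role as in \cite{DY}, and $\delta/\e$ corresponds to the reinforcement parameter of the ORRW.

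\subsection{Convergence to the flow}
\begin{theorem}\label{thm:flow}
There is $C=C(d)$ with the following property. Fix $\bU$ and $T<\infty$, and assume one of
\begin{enumerate}
\item[(a)] $\delta\geq\e|\log\e|^C$ and $\sr(T)<r_{\rm crit}$;
\item[(b)] $\delta\geq\e^{1/2}|\log\e|^C$.
\end{enumerate}
Then for every $\gamma>0$, with probability tending to $1$ as $\e\to0$,
\[
\bU^{+(\sr(t)-\gamma)}\subseteq\bU^\e(t)\subseteq\bU^{+(\sr(t)+\gamma)}\qquad\text{for all }t\in[0,T].
\]
\end{theorem}

These inclusions exclude both microscopic holes in the bulk and thin tentacles. The conclusion fails just below the range in (a).

\begin{prop}\label{prop:converse}
Suppose $\delta\leq\e|\log\e|^{-3}$, and fix $r>0$. At the first time the particle leaves $\bU^{+r}$, the volume of the set tends to $|\bU|$ in probability.
\end{prop}

\subsubsection{Proof sketch for Theorem \ref{thm:flow}}
Rescale so that the balls have radius $1$. We show that while the interface advances by order one, the rings fall almost uniformly on the set, down to scales below $1$. The growth is then close to first-passage percolation on all scales at once. This gives geometric control of the set, which lets us prove uniformity for the next step.

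Uniformity is proved with a corrector, the solution of a Neumann problem in the current set. The corrector jumps whenever a ball is added, and it is evaluated at the center of that ball. At radius $\sigma$ there are about $\sigma^{d-1}$ jumps per step, and we have no control of their signs. The key estimate, Proposition \ref{prop:jumps}, says that in case (a) their absolute values sum to a power of $\log\sigma$. A maximum principle first moves the source of the corrector deep into the set. For a deep source, the squares of the jumps are bounded by the decrease of an effective resistance. That decrease is small, because a map close to the identity takes the set at the end of the step into the set at its beginning.

Several of these ideas have precedents. Potentials that change with the environment are used in \cite{Da,ABGK,KSS}. In \cite{BP}, jumps of a potential are bounded by Cauchy--Schwarz against a monotone quantity. The deformation is a form of the Rellich identity. That a curved limit shape forces geodesics to be nearly straight goes back to Newman \cite{Ne}.

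\subsection{Long times: the shape theorem and recurrence}\label{sec:long}
Now take $\e=1$ and $U(0)=B(0,1)$, and define
\[
\sr_\lambda(t):=\Big(\frac{(d+1)\sv}{\omega_d}\int_0^t\lambda(s)\,ds\Big)^{\frac1{d+1}}.
\]

\begin{theorem}\label{thm:shape}
There is $C=C(d)$ such that for all large $N$, each of the following holds with probability at least $1-1/N$.
\begin{enumerate}
\item Let the rate be a constant $\lambda\leq(\log N)^{-C}$. For all $t$ with $(\log N)^{20}\leq\sr_\lambda(t)\leq N$,
\[
B\big(0,(1-\tfrac1{\log N})\sr_\lambda(t)\big)\subseteq U(t)\subseteq B\big(0,(1+\tfrac1{\log N})\sr_\lambda(t)\big).
\]
\item Let $\lambda(t)=(\log(N+t))^{-\beta}$ with $\beta\geq C$. As $t\to\infty$,
\[
B\big(0,(1-o(1))\sr_\lambda(t)\big)\subseteq U(t)\subseteq B\big(0,(1+o(1))\sr_\lambda(t)\big).
\]
The particle spends infinite time in every nonempty open set, and its occupation profile is a cone:
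\[
\sup_{x\in\Z^d}\Big|\sv\int_0^t\lambda(s)\mathbf 1_{\{X(s)\in x+[0,1)^d\}}\,ds-\big(\sr_\lambda(t)-|x|\big)_+\Big|=o(\sr_\lambda(t)).
\]
\end{enumerate}
\end{theorem}

For a fixed small rate, part (1) gives the law $t^{1/(d+1)}$, with its constant, up to radius $\exp(\lambda^{-c})$. Part (2) holds for all time.

We do not prove the shape theorem for a fixed rate and all time. Our errors add up over dyadic scales, and this forces the logarithms. We also do not know whether condition (a) suffices beyond $r_{\rm crit}$. Finally, two features of Definition \ref{def:model} matter. Rotation invariance makes the first-passage shape a Euclidean ball, whereas no curvature bound is known on $\Z^d$ for $d\geq3$. The Poisson clock makes the averaged growth monotone, which it would not be if rings were triggered by the exact boundary local time.

\subsection{Organization of the paper}
Section \ref{sec:examples} gives examples. Section \ref{sec:hom} states the homogenization estimate, and Section \ref{sec:proofs} deduces the main results from it. The estimate is proved in Section \ref{sec:homproof}, except for the bound on the jumps of the corrector, which is the subject of Section \ref{sec:jumps}. The appendices treat reflecting Brownian motion and first-passage percolation.

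\section{Some examples}\label{sec:examples}
\subsection{Star-shaped sets}
Let $\bU$ be star-shaped about $0$, and let $k\in\overline\bU$ be nearest to $y\notin\overline\bU$. Moving $k$ towards $0$ cannot bring it closer to $y$, so $k\cdot(y-k)\geq0$. Hence $y\cdot(y-k)>0$ for every nearest point $k$, and $y$ is not critical. Case (a) therefore applies for every $T$. This includes non-convex sets, whose interface forms creases in finite time. If $\bU=B(0,a)$, the limit is the ball of radius $(a^{d+1}+(d+1)\sv t/\omega_d)^{1/(d+1)}$.

\subsection{Changes of topology}
For the shell $\{a<|x|<b\}$, the origin is the only critical point, and $r_{\rm crit}=a$. For a round solid torus in $\R^3$, $r_{\rm crit}$ is the radius of the hole. Case (a) describes the growth until the cavity or the hole closes, and case (b) continues through that time.

\section{Homogenization}\label{sec:hom}
From now on the balls have radius $1$. Fix $M\geq2$. We assume that $U(0)=K^{+R}$, where $R\geq1$ and $K$ is compact and connected, with $0\in K$ and $\diam K\leq MR$. In particular, $U(t)$ is always a union of unit balls. Let $N$ be large in terms of $d$ and $M$, and set $\ell(\sigma)=\log(N+\sigma)$.

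We index the process by the \emph{level} $R+\sv\int_0^t\lambda(s)|U(s)|^{-1}ds$. It tends to infinity almost surely, because each ring adds volume at most $\omega_d$. Let $\st(\sigma)$ be the time at which the level equals $\sigma$. Set $V_\sigma=U(\st(\sigma))$ for $\sigma\geq R$, and $V_\sigma=K^{+\sigma}$ for $0\leq\sigma<R$. Then
\begin{equation}\label{eq:clock}
\int_R^\sigma|V_s|\,ds=\sv\int_0^{\st(\sigma)}\lambda(t)\,dt.
\end{equation}
The compensator of the number of rings in a Borel set $D$ between levels $s$ and $s'$ is
\[
I_D(s,s'):=\int_{\st(s)}^{\st(s')}\lambda(t)\mathbf 1_D(X(t))\,dt.
\]
We will use Meyer's time change theorem \cite{Me}. It says that counting processes with continuous compensators and no common jumps are, on an enlarged space, independent unit Poisson processes evaluated at those compensators. It applies to the rings in disjoint sets.

Let $h=h(d)\leq1/3$ be a small constant, chosen in Section \ref{sec:conclusion}. A \emph{grid level} is an element of $R+h\Z_{\geq0}$, and a \emph{window} is an interval $(\sigma,\sigma+h]$ with $\sigma$ a grid level. Link two rings of the same window if their positions are at distance less than $1$. The window is \emph{sparse} if every resulting cluster has at most $\ell(\sigma)^2$ rings.

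\begin{definition}
For a grid level $\sigma$, let $\cG_\sigma$ be the event that all windows below $\sigma$ are sparse and that, for all grid levels $a<b\leq\min(\sigma,3a)$,
\begin{equation}\label{eq:sandwich}
V_a^{+(b-a-e)}\subseteq V_b\subseteq V_a^{+(b-a+e)},\qquad\text{where }e=\ell(b)^{-3}(b-a)+\ell(b)^{13}.
\end{equation}
\end{definition}

\begin{lemma}\label{lem:sandwich}
Let $\ell=\ell(\sigma)$ and $E(\rho)=C\ell^{-3}\rho+\ell^{15}$. On $\cG_\sigma$, the inclusions \eqref{eq:sandwich} hold with $e=E(b-a)$ for all real $0\leq a\leq b\leq\sigma$ with $b\geq\sigma/2$.
\end{lemma}
\begin{proof}
Below level $R$ there is no error. Above it, cut $[a,b]$ at $b/2,b/4,\dots$ and round the endpoints of each piece to the grid. Since $V_s$ increases with $s$, rounding costs at most $2h$ per piece. There are $O(\ell)$ pieces. The $j$-th has length $\lesssim2^{-j}(b-a)$, and $\ell(\cdot)\geq c\ell/(1+j)$ on it. Now add up the errors.
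\end{proof}

\begin{definition}\label{def:regular}
A level $\sigma$ is \emph{regular} if there is a vector field $Z$ on $\R^d$, with $|Z|\leq1$ and Lipschitz constant at most $M/\sigma$, such that $Z(y)\cdot(y-k)\geq|y-k|/M$ whenever $k\in K$ and
\[
(1-M^{-1})\sigma\leq\dist(y,K)\leq|y-k|\leq(1+M^{-1})\sigma.
\]
Set $\Gamma(\sigma)=1$ if $\sigma$ is regular, and $\Gamma(\sigma)=\sqrt\sigma$ otherwise.
\end{definition}

\begin{prop}\label{prop:hom}
There is $C_0=C_0(d)$ with the following property. Let $\sigma$ be a grid level, write $\ell=\ell(\sigma)$, and assume that almost surely
\begin{equation}\label{eq:rate}
\lambda(\st(\sigma))\,\Gamma(\sigma)\leq\ell^{-C_0}.
\end{equation}
Let $D$ be a Borel set of diameter at most $1$. On $\cG_\sigma$, with conditional probability at least $1-e^{-c\ell^2}$ given the past at time $\st(\sigma)$, the window $(\sigma,\sigma+h]$ is sparse and
\begin{equation}\label{eq:hom}
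\sup_{\sigma\leq s\leq\sigma+h}\Big|I_D(\sigma,s)-\frac1\sv\int_\sigma^s|D\cap V_{s'}|\,ds'\Big|\leq\ell^{-4d-5}.
\end{equation}
\end{prop}

We prove this in Sections \ref{sec:homproof} and \ref{sec:jumps}, after deducing the main results.

\section{Proofs of Theorems \ref{thm:flow} and \ref{thm:shape}}\label{sec:proofs}
\subsection{Comparison with first-passage percolation}
The following lemma is proved in Appendix \ref{app:fpp}.

\begin{lemma}\label{lem:fpp}
There is $\sv\in(0,\infty)$ such that for $\rho\geq2$, the following hold with probability at least $1-C\exp(-c\rho^{1/8})$.
\begin{enumerate}
\item For all $x,x'\in B(0,\rho)$, we have $\big|\sv T_1(x,x')-|x-x'|\big|\lesssim\rho^{3/4}$.
\item Every $1$-path that starts in $B(0,\rho)$ and has $m\geq\rho$ points has weight at least $cm$.
\end{enumerate}
\end{lemma}

\begin{prop}\label{prop:master}
Let $S\in(R,\infty]$, and assume \eqref{eq:rate} at all grid levels below $S$. With probability at least $1-1/N$, the event $\cG_\sigma$ holds at all grid levels $\sigma<S+h$. In that case, for all real $\sigma\in[R,S]$,
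\begin{equation}\label{eq:master}
K^{+(\sigma-e)}\subseteq V_\sigma\subseteq K^{+(\sigma+e)},\qquad\text{where }e=\ell(\sigma)^{-2}\sigma+\ell(\sigma)^{16}.
\end{equation}
\end{prop}
\begin{proof}
The second claim is Lemma \ref{lem:sandwich} with $a=0$. The event $\cG_R$ is trivial. So it suffices to show $\bP(\cG_{b-h}\setminus\cG_b)\leq e^{-c\ell(b)^2}$ for grid levels $R<b<S+h$, and to sum over $b$. Write $\ell=\ell(b)$. We work on $\cG_{b-h}$, and we may discard $(N+b)^C$ events of probability at most $e^{-c\ell^2}$. By Proposition \ref{prop:hom}, we may assume that the last window is sparse. Then $V_b\subseteq B(0,(N+b)^2/2)$. It remains to prove \eqref{eq:sandwich} for a fixed grid level $a\in[b/3,b)$.

Set $\eta=\ell^{-4}$ and $\rho=b-a+\ell^{16}$. With $e$ as in \eqref{eq:sandwich}, we have $\rho^{3/4}\leq\eta\rho=e/\ell$. Tile $B(0,(N+b)^2)$ by cubes of side $\eta$, called cells. Apply Proposition \ref{prop:hom} to all cells and all windows in $(a,b]$. We may assume that for every cell $Q$ and all $a\leq s\leq s'\leq b$,
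\begin{equation}\label{eq:cells}
\Big|I_Q(s,s')-\frac1\sv\int_s^{s'}|Q\cap V_u|\,du\Big|\leq\eta^{d+1}(s'-s+1).
\end{equation}
By Meyer's theorem, the first ring in $Q$ after level $a$ occurs when $I_Q(a,\cdot)$ reaches $\eta^d\xi_Q$, where the $\xi_Q$ are independent exponentials of mean $\eta^{-d}$. We realize $\xi_Q$ as the smallest weight in $Q$ of a Poisson process as in Section \ref{sec:main}.

Let $r_\pm=1\pm3\sqrt d\,\eta$. The map $(y,\xi)\mapsto(y/r,r^d\xi)$ preserves the law of the Poisson process and takes $r$-paths to $1$-paths. By Lemma \ref{lem:fpp}, we may therefore assume the following for all $x\in B(0,(N+b)^2)$. First,
\begin{equation}\label{eq:fppused}
\big|\sv T_{r_\pm}(x,x')-|x-x'|\big|\lesssim\eta\rho\qquad\text{whenever }|x-x'|\leq2\rho.
\end{equation}
Second, an $r_\pm$-path from $x$ of weight $w$ has at most $C(w+\rho)$ points.

\emph{The inner inclusion.} We may assume $b-a>e$. Let $x'\in V_a^{+(b-a-e)}$, and choose $B(x,1)\subseteq V_a$ with $|x-x'|\leq b-a-e+1$. Take an $r_-$-path from $x$ to $x'$ of weight at most $T_{r_-}(x,x')+1$. Let $Q_1,\dots,Q_m$ be the cells of its points, so that $m\lesssim\rho$ and $Q_1\subseteq V_a$. If $Q_i\subseteq V_s$, then by \eqref{eq:cells} a ring has occurred in $Q_i$ by level $s+\sv\xi_{Q_i}+C\eta(\xi_{Q_i}+1)$, provided this level is at most $b$. The ball of that ring covers $Q_{i+1}$, or covers $x'$ if $i=m$. By \eqref{eq:fppused}, these delays add up to at most $|x-x'|+C\eta\rho\leq b-a$. Hence $x'\in V_b$.

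\emph{The outer inclusion.} For a cell $Q$ meeting $V_b$, let $s(Q)$ be the first level $s\geq a$ at which $Q$ meets $V_s$. Then $I_Q(a,s(Q))=0$. If $s(Q)>a$, then $Q$ meets the ball of a ring at level $s(Q)$, and this ring lies in a cell $Q'$ with $s(Q')<s(Q)$.

Let $x'\in V_b\setminus V_a$. Start from the cell of a ring whose ball covers $x'$, and trace back as above. We obtain distinct cells $Q_1,\dots,Q_m$ with $s(Q_1)=a$, such that $Q_i$ has a ring in $(a,s(Q_{i+1})]$. Here $s(Q_{m+1}):=b$. The points of smallest weight in these cells form an $r_+$-path from some $x\in V_a$ to $x'$. By \eqref{eq:cells}, its weight $w$ satisfies
\[
\sv w\leq b-a+C\eta(b-a+m).
\]
Since $m\lesssim w+\rho$, we get $\sv w\leq b-a+C\eta\rho$. By \eqref{eq:fppused}, no initial part of the path can reach distance $b-a+e$ from $x$. Thus $|x-x'|<b-a+e$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:flow}}
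For small $r_0>0$, the set $K_0=\{x:\dist(x,\bU^c)\geq r_0\}$ is connected and $\bU=K_0^{+r_0}$. Translate so that $0\in K_0$. Fix $r_1>\sr(T)$, with $r_1<r_{\rm crit}$ in case (a). Dilate space by $\e^{-1}$ and time by $\e^{-2}$. We are then in the setting of Section \ref{sec:hom}, with
\[
K=K_0/\e,\qquad R=r_0/\e,\qquad\lambda=\e/\delta,\qquad N=1/\e,\qquad S=(r_0+r_1)/\e.
\]
In case (b), condition \eqref{eq:rate} holds if $C=C_0+1$ and $\e$ is small.

In case (a), it holds once we show that all levels in $[R,S]$ are regular, with $M$ independent of $\e$. Consider the compact set of pairs $(y,k)$ such that $r_0\leq\dist(y,K_0)\leq r_0+r_1$ and $k\in K_0$ is nearest to $y$. If $y\in\partial\bU$, then $k$ is unique. Otherwise the directions of $y-k$ are those from the nearest points of $\overline\bU$, and $y$ is not critical. In both cases, some unit vector has positive inner product with every $y-k$. The same vector works near $y$. A partition of unity gives a smooth, compactly supported field $Z$ with $|Z|\leq1$ and $Z(y)\cdot(y-k)>0$ on all these pairs. By compactness, the inequality holds with a margin on nearby pairs. This is Definition \ref{def:regular} for large $M$, and that definition is invariant under dilation.

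By Proposition \ref{prop:master}, with probability at least $1-\e$, the set $A_s=\e V_{(r_0+s)/\e}$ lies between $\bU^{+(s-o(1))}$ and $\bU^{+(s+o(1))}$, uniformly in $s\in[0,r_1]$. By \eqref{eq:clock}, we have $\bU^\e(t)=A_{s(t)}$, where $\int_0^{s(t)}|A_s|\,ds=\sv t$. The integrand is bounded, is at least $|\bU|$, and tends to $|\bU^{+s}|$ for almost every $s$. Hence $s(t)\to\sr(t)$ uniformly on $[0,T]$. \qed

\subsection{Proof of Theorem \ref{thm:shape}}
Take $K=\{0\}$, $R=1$ and $M=2$. Every level is regular, with $Z(y)=y/\max(|y|,\sigma)$. Take $C=C_0+1$. In part (1), condition \eqref{eq:rate} holds up to $S=2N$. In part (2), it holds with $S=\infty$, because $\sigma\leq1+\st(\sigma)$. On the event of Proposition \ref{prop:master}, \eqref{eq:clock} and \eqref{eq:master} give
\[
\sr_\lambda(\st(\sigma))=\big(1+O(\ell(\sigma)^{-2})\big)\sigma\qquad\text{for }\ell(\sigma)^{19}\leq\sigma\leq S.
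\]
Together with \eqref{eq:master}, this proves the inclusions in both parts.

For the rest of part (2), fix a tiling of $\R^d$ by cubes of side $1/k$, with $k\geq d$ an integer. Only polynomially many of them meet $V_{\sigma+h}$. By Proposition \ref{prop:hom} and Borel--Cantelli, almost surely on our event, \eqref{eq:hom} holds for all these cubes in all but finitely many windows. Summing over windows and using \eqref{eq:master}, we find
\[
\sv I_D(1,\sigma)=|D|\,\big(\sigma-\dist(0,D)\big)_++o(\sigma),
\]
uniformly over the cubes $D$. This gives the cone profile. It also shows that $I_D(1,\infty)=\infty$ for each cube. As $k$ is arbitrary and $\lambda$ is bounded, the particle spends infinite time in every nonempty open set. \qed

\subsection{Proof of Proposition \ref{prop:converse}}
Here the radius is $\e$ and the rate is $(\e\delta)^{-1}$. Just after a ring, the particle is at the center of a ball of radius $\e$ contained in the set. It leaves this ball before the next ring with probability at most $C\exp(-c\sqrt{\e/\delta})$. The expected number of rings in a fixed time $t$ is $t\e^{-2}(\e/\delta)$. The product of these two quantities tends to $0$. So with probability tending to $1$, the particle moves as a free Brownian motion for time $t$ after the first ring. If $t$ is large, this motion leaves $\bU^{+r}$ with probability close to $1$. Its path has zero volume, so the volume of the $\e$-neighborhood of the path tends to $0$. \qed

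\section{Proof of Proposition \ref{prop:hom}}\label{sec:homproof}
In this section and the next, we fix $\sigma$, condition on the past at time $\st(\sigma)$, and assume $\cG_\sigma$. Write $V=V_\sigma$, $\ell=\ell(\sigma)$, $\Gamma=\Gamma(\sigma)$ and $\dep(y)=\dist(y,V^c)$. The letter $L$ denotes a power $\ell^C$ whose exponent depends only on $d$, not on $C_0$, and may change from line to line. It absorbs constants that depend on $M$.

Let $\tau$ be the first time at which a cluster of the current window has more than $\ell^2$ rings. If there is no such time, let $\tau=\st(\sigma+h)$. A \emph{current domain} is a set $W=U(t)$ with $\st(\sigma)\leq t<\tau$. It satisfies $V\subseteq W\subseteq V^{+\ell^2}$. Finally, define a reference ball $B_*\subseteq V$ by $B_*=B(0,\sigma/4)$ if $\sigma\geq\ell^{20}$, and $B_*=B(0,1)$ otherwise.

\subsection{Geometry of the current domain}
\begin{lemma}\label{lem:geo}
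Let $W$ be a current domain and $f\in H^1(W)$.
\begin{enumerate}
\item For all $x\in\R^d$ and $\rho\geq1$, we have $\|f-f_{B_*}\|_{L^2(W\cap B(x,\rho))}\leq L\rho\|\nabla f\|_{L^2(W)}$.
\end{enumerate}
If $\sigma\geq\ell^{20}$, the following also hold.
\begin{enumerate}\setcounter{enumi}{1}
\item If $1\leq\rho\leq\sigma/20$ and $f=0$ on $\{\dep\geq\rho\}$, then $\|f\|_{L^2(W)}\leq L\rho\|\nabla f\|_{L^2(W)}$.
\item The points of $W$ of depth at most $1$ in any ball of radius $r\geq1$ can be covered by $Lr^{d-1}$ unit balls.
\item If $\sigma$ is regular, $y\in W$ and $\dep(y)\leq2\ell^{17}$, then $\dep(y-\ell^{17}Z(y))\geq2$.
\end{enumerate}
\end{lemma}
\begin{proof}
Assume first that $\sigma\geq\ell^{20}$. Let $\rho_j=2^{-j}\sigma$, and let $J\lesssim\ell$ be the largest index with $\rho_J\geq\ell^{18}$. For $j\leq J$ we have $E(\rho_j)\lesssim\ell^{-3}\rho_j$. Given any $y_J\in V_{\sigma-\rho_J}$, Lemma \ref{lem:sandwich} provides points $y_j\in V_{\sigma-\rho_j}$, for $j=J-1,\dots,0$, such that
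\begin{equation}\label{eq:back}
|y_{j-1}-y_j|\leq(1+C\ell^{-3})\rho_j,\qquad B\big(y_j,(1-C\ell^{-3})\rho_j\big)\subseteq V,\qquad y_0\in K.
\end{equation}

\emph{Parts (1) and (2).} Fix $y\in W$. The center of each added ball lies in an earlier ball or in $U(0)$. Follow these balls back from $y$ until we reach a point of $V_{\sigma-\rho_J}\cup U(0)$. This crosses at most $L$ windows and uses at most $\ell^2$ balls in each. If the point reached is not in $V_{\sigma-\rho_J}$, then it lies in $B(k,R)$ for some $k\in K$. In that case, slide a unit ball towards $k$ inside $B(k,R)$, by a distance at most $\rho_J$. Either way, at most $L$ unit balls in $W$ lead from $y$ to a point $y_J\in V_{\sigma-\rho_J}$.

Continue the chain with the balls $B(y_j,0.9\rho_j)$ for $j=J,\dots,0$. Since $K$ is connected, at most $L$ balls of radius $0.9\sigma$ centered on $K$ then lead to $B(0,0.9\sigma)$. End the chain with $B_*$.

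The chain has at most $L$ balls. Consecutive balls overlap in at least a fraction $1/L$ of each, and a ball of radius $r$ lies within distance $Lr$ of $y$. Apply the pointwise Poincar\'e inequality in the first ball and the $L^1$ Poincar\'e inequality in the others. At each Lebesgue point $y$ of $f$, and for each ball $B$ of radius $r$ in the chain, we get
\begin{equation}\label{eq:riesz}
|f(y)-f_B|\leq L\int_{W\cap B(y,Lr)}\frac{|\nabla f(z)|}{|y-z|^{d-1}}\,dz.
\end{equation}
If $\sigma<\ell^{20}$, then \eqref{eq:riesz} still holds for $B=B_*$. Indeed, at most $L$ unit balls lead back to $U(0)$, and at most $L$ more lead inside $U(0)$ to $B(0,1)$.

For (1), take $B=B_*$ and split the integral at $|y-z|=\rho$. By Young's inequality, the near part has $L^2$ norm at most $L\rho\|\nabla f\|_2$. By Cauchy--Schwarz, the far part is pointwise at most $L\rho^{1-d/2}\|\nabla f\|_2$. For (2), take the largest $j\leq J$ with $\rho_j\geq20\rho$. Then $f=0$ on $B(y_j,0.9\rho_j)$ and $\rho_j\leq L\rho$, so \eqref{eq:riesz} and Young's inequality give the claim.

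\emph{Straightness.} Now let $y\in W$ have depth at most $2\ell^{17}$. This time use Lemma \ref{lem:sandwich} to choose $y_J$ with $|y-y_J|\leq(1+C\ell^{-3})\rho_J$. By \eqref{eq:back},
\[
(1-C\ell^{-3})\rho_j-2\ell^{17}\leq|y-y_j|\leq(1+C\ell^{-3})\rho_j.
\]
Write $p_j=|y-y_j|$ and $\mathbf e_j=(y-y_j)/p_j$. The identity
\[
|y_{j-1}-y_j|^2=(p_{j-1}-p_j)^2+p_{j-1}p_j|\mathbf e_{j-1}-\mathbf e_j|^2
\]
gives $|\mathbf e_{j-1}-\mathbf e_j|^2\lesssim\ell^{-3}+\ell^{17}/\rho_j$. Taking square roots and summing, we obtain
\begin{equation}\label{eq:straight}
|\mathbf e_j-\mathbf e_0|\lesssim\ell^{-1/2}\qquad\text{for }0\leq j\leq J.
\end{equation}

\emph{Part (3).} Divide the points of depth at most $1$ into $C$ classes, so that in each class $\mathbf e_0$ is within $1/100$ of a fixed unit vector $\mathbf e$. Let $y,y'$ belong to one class, with $\rho_J\leq|y-y'|\leq\sigma$. Choose $j$ with $|y-y'|\in[\rho_j/2,\rho_j]$. If $y-y'$ made an angle at most $\pi/4$ with $\mathbf e$, then \eqref{eq:straight} would give $|y'-y_j|\leq0.8\rho_j$. This contradicts $\dep(y')\leq1$. The same applies to $y'-y$. So the projections of $y$ and $y'$ along $\mathbf e$ are at distance at least $|y-y'|/\sqrt2$. Hence a $\rho_J$-separated subset of a class has at most $Cr^{d-1}$ points in a ball of radius $r\leq\sigma/2$. This proves (3) for such $r$. For larger $r$, cover $W$ by $L$ balls of radius $\sigma/2$.

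\emph{Part (4).} Lemma \ref{lem:sandwich} gives $\dist(y,K)\geq\sigma-E(\sigma)-2\ell^{17}$, so Definition \ref{def:regular} applies with $k=y_0$. By \eqref{eq:straight}, $Z(y)\cdot\mathbf e_J\geq1/(2M)$. Therefore
\[
|y-\ell^{17}Z(y)-y_J|\leq p_J-\frac{\ell^{17}}{2M}+\frac{\ell^{34}}{2p_J}\leq\rho_J-\frac{\ell^{17}}{2M}+C\ell^{16}.
\]
The claim follows from the inclusion in \eqref{eq:back} with $j=J$.
\end{proof}

\subsection{The corrector}
For a current domain $W$ and $g\in L^2(W)$, let $G^Wg$ be the function $v\in H^1(W)$ with $v_{B_*}=0$ and
\begin{equation}\label{eq:neumann}
\int_W\nabla v\cdot\nabla f=\int_Wg\,(f-f_{B_*})\qquad\text{for all }f\in H^1(W).
\end{equation}
Thus $-\Delta v=g-(\int_Wg)\mu_*$ with Neumann boundary conditions, where $\mu_*=\mathbf 1_{B_*}/|B_*|$. The operator $G^W$ is symmetric.

The corrector for $D$ is $v_t=G^{U(t)}\mathbf 1_D$. Taking $f=v_t$ in \eqref{eq:neumann} and using Lemma \ref{lem:geo}(1) gives $\|\nabla v_t\|_2\leq L$. A second use of Lemma \ref{lem:geo}(1), followed by the local bound \eqref{eq:moser}, gives
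\begin{equation}\label{eq:sup}
\|v_t\|_\infty\leq L_1\qquad\text{for }\st(\sigma)\leq t<\tau,
\end{equation}
where $L_1$ is a fixed power of $\ell$. The next estimate is deterministic. It is proved in Section \ref{sec:jumps}.

\begin{prop}\label{prop:jumps}
Summing over the ring times in $(\st(\sigma),\tau)$, we have
\[
\sum_t|v_t(X(t))-v_{t-}(X(t))|\leq L\Gamma.
\]
\end{prop}

\subsection{An exponential martingale}
For the rest of this section, time integrals start at $\st(\sigma)$. Set $\lambda_0=\lambda(\st(\sigma))$ and $\zeta=\sqrt{\lambda_0\Gamma}\leq\ell^{-C_0/2}$. Define
\[
I(t)=\int^t\lambda\mathbf 1_D(X)\,ds,\qquad I_*(t)=\int^t\lambda\mu_*(X)\,ds,\qquad Y_D(t)=I(t)-\int^t|D\cap U(s)|\,dI_*(s).
\]

\begin{lemma}\label{lem:mg}
With probability at least $1-2e^{-\ell^2}$, we have $|Y_D(t)|\leq L\zeta(1+I_*(t))$ for all $t\in[\st(\sigma),\tau]$.
\end{lemma}
\begin{proof}
Let $\theta=\pm\zeta/(\lambda_0L_1)$ and $\varphi_t=1+\theta\lambda(t)v_t(X(t))$. By \eqref{eq:sup}, $|\varphi_t-1|\leq\zeta\leq1/4$. Consider
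\[
\mathscr E_t=\frac{\varphi_t}{\varphi_{\st(\sigma)}}\exp\Big(-\theta\int^t\frac{(\lambda'v_s+\lambda\Delta v_s)(X(s))}{\varphi_s}\,ds\Big)\prod_{\st(\sigma)<s\leq t}\frac{\varphi_{s-}}{\varphi_s},
\]
where the product is over ring times. Between rings this is a martingale, by \eqref{eq:dynkin} and the product rule. At rings it is continuous by construction. So, stopped at $\tau$, it is a positive local martingale started from $1$. Hence $\sup_t\log\mathscr E_t\leq\ell^2$ with probability at least $1-e^{-\ell^2}$.

Now use $-\Delta v_s=\mathbf 1_D-|D\cap U(s)|\mu_*$, together with $|1/\varphi_s-1|\leq2\zeta$ and $\int|\lambda'|\leq\lambda_0$. By \eqref{eq:sup} and Proposition \ref{prop:jumps},
\[
\log\mathscr E_t\geq\theta Y_D(t)-2\zeta|\theta|\big(I(t)+I_*(t)\big)-|\theta|\lambda_0L\Gamma.
\]
Using both signs of $\theta$, and $\lambda_0\leq\lambda_0\Gamma=\zeta^2$, we obtain $|Y_D|\leq2\zeta(I+I_*)+L\zeta$ before time $\tau$. Since $I\leq I_*+|Y_D|$, the claim follows. It extends to $t=\tau$ by continuity.
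\end{proof}

\subsection{Proof of Proposition \ref{prop:hom}}\label{sec:conclusion}
Tile $\R^d$ by cubes of side $1/d$. At most $L|V|$ of them meet $V^{+(\ell^2+1)}$, since $V$ is a union of unit balls. With probability at least $1-e^{-c\ell^2}$, the conclusion of Lemma \ref{lem:mg} holds for $D$ and for all these cubes. Summing over the cubes gives
\[
\Big|\int^t\lambda\,ds-\int^t|U(s)|\,dI_*(s)\Big|\leq L\zeta(1+I_*(t))|V|\qquad\text{for }t\leq\tau.
\]
Integrate by parts against the decreasing function $|U(s)|^{-1}\leq|V|^{-1}$. If $t=\st(s)\leq\tau$, we find
\[
\big|(s-\sigma)/\sv-I_*(t)\big|\leq L\zeta(1+I_*(t)).
\]
For large $C_0$ this forces $I_*(t)\lesssim1$. Integrate by parts once more, against the increasing function $|D\cap U(\cdot)|\leq1$. Then Lemma \ref{lem:mg} bounds the difference in \eqref{eq:hom} by $L\zeta$ up to time $\tau$, for $D$ and for each cube. We fix $C_0$ so large that $L\zeta\leq\ell^{-4d-5}$.

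It remains to show that the window is sparse, so that $\tau=\st(\sigma+h)$. We have just shown that each cube has compensator at most $2h/\sv$ at time $\tau$. By Meyer's theorem, the numbers of rings in the cubes, up to and including time $\tau$, are then bounded by independent Poisson variables of mean $2h/\sv$. Link cubes at distance less than $1$, and choose $h$ small. By a Peierls bound, the sum of these variables over the cluster of nonzero cubes containing a given cube has an exponential tail. So no cluster has more than $\ell^2$ rings, except with probability $e^{-c\ell^2}$. \qed

\section{Proof of Proposition \ref{prop:jumps}}\label{sec:jumps}
\subsection{Preliminary notation}
Rings that do not change the set contribute nothing. Let $x_1,\dots,x_m$ be the positions of the other rings before $\tau$. Set $W_0=V$ and $W_i=W_{i-1}\cup B(x_i,1)$. Each $x_i$ has depth less than $1$, and each unit ball contains at most $C\ell^2$ of these points. If $\sigma<\ell^{20}$, then $m\leq L$ and \eqref{eq:sup} gives the result. So assume $\sigma\geq\ell^{20}$. By Lemma \ref{lem:geo}(3),
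\begin{equation}\label{eq:count}
\#\{i:|x_i-x|\leq r\}\leq Lr^{d-1}\qquad\text{for all }x\in\R^d\text{ and }r\geq1.
\end{equation}

We regard the $i$-th jump as a linear functional of the source. Let $\nu_i$ be the uniform probability density on a small ball centered at $x_i$ and contained in $W_{i-1}\cap B(x_i,1)$. On $W_{i-1}$, define
\[
\psi_i=G^{W_i}\nu_i-G^{W_{i-1}}\nu_i.
\]
Let $g\in L^2(W_{i-1})$ vanish on $B(x_i,1)$. Symmetry and the mean value property give
\begin{equation}\label{eq:dual}
\int g\psi_i=G^{W_i}g(x_i)-G^{W_{i-1}}g(x_i).
\end{equation}
By \eqref{eq:moser} and Lemma \ref{lem:geo}(1), the right side is at most $L\sigma\|g\|_2$ in absolute value. Hence
\begin{equation}\label{eq:crude}
\|\psi_i\|_{L^2(W_{i-1}\setminus B(x_i,1))}\leq L\sigma.
\end{equation}
Finally, if $f\in H^1(W_{i-1})$ vanishes on $B(x_i,1)$, then it extends by zero to an element of $H^1(W_i)$. Applying \eqref{eq:neumann} in both domains gives
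\begin{equation}\label{eq:harmonic}
\int_{W_{i-1}}\nabla\psi_i\cdot\nabla f=0.
\end{equation}
So $\psi_i$ is harmonic, with Neumann boundary conditions, away from $B(x_i,1)$.

\subsection{Deep sources}
\begin{lemma}\label{lem:deep}
Let $\ell^{20}\leq\rho\leq\sigma/20$ and $\dep(y)\geq\rho/2$. Then
\[
\sum_{i=1}^m\psi_i(y)^2\leq L\Gamma^2\rho^{1-d}.
\]
\end{lemma}
\begin{proof}
Let $g$ be the uniform probability density on $B(y,\rho/8)$, and set $u_i=G^{W_i}g$. By \eqref{eq:dual} and the mean value property, $\psi_i(y)=u_i(x_i)-u_{i-1}(x_i)$. Define the currents and resistances
\[
\Theta_i=\mathbf 1_{W_i}\nabla u_i\in L^2(\R^d;\R^d),\qquad\mathscr R_i=\|\Theta_i\|_2^2.
\]
Lemma \ref{lem:geo}(1) gives $\mathscr R_i\leq L\rho^{2-d}$. For $i\leq j$, testing the equation for $u_i$ against $u_j$ gives $\langle\Theta_i,\Theta_j\rangle=\int gu_j=\mathscr R_j$. Thus the increments of $\Theta$ are orthogonal, and
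\[
\|\Theta_i-\Theta_j\|_2^2=\mathscr R_i-\mathscr R_j.
\]

Write $B_i=B(x_i,1)$. The function $u_i$ is harmonic on $B_i$, so $u_i(x_i)$ is its average there. Apply \eqref{eq:moser} to $u_{i-1}-u_i(x_i)$. Then use Lemma \ref{lem:geo}(1) and the Poincar\'e inequality on $B_i$:
\begin{align*}
|\psi_i(y)|&\lesssim\|u_{i-1}-u_i\|_{L^2(W_{i-1}\cap B_i)}+\|u_i-u_i(x_i)\|_{L^2(B_i)}\\
&\leq L\|\Theta_{i-1}-\Theta_i\|_2+C\|\Theta_i\|_{L^2(B_i)}.
\end{align*}
The balls $B_i$ lie in $\{\dep<2\}$ and overlap at most $L$ times. Therefore
\begin{equation}\label{eq:squares}
\sum_i\psi_i(y)^2\leq L(\mathscr R_0-\mathscr R_m)+L\int_{\{\dep<2\}}\max_i|\Theta_i|^2.
\end{equation}
The Rademacher--Menshov inequality states that for orthogonal $a_1,\dots,a_n\in L^2$,
\[
\Big\|\max_k|a_1+\dots+a_k|\Big\|_2^2\lesssim\log^2(n+1)\sum_k\|a_k\|_2^2.
\]
Its dyadic proof applies to vector-valued functions without change. Since $\log(m+2)\lesssim\ell$, the right side of \eqref{eq:squares} is at most $L\mathscr R_0\leq L\rho^{2-d}$. This proves the lemma when $\Gamma=\sqrt\sigma$.

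When $\sigma$ is regular, we gain a factor $\rho$ by a deformation. Set
\[
\chi=\min\{1,(2-8\dep/\rho)_+\},\qquad F(z)=z-\ell^{17}\chi(z)Z(z).
\]
The map $F-\mathrm{id}$ has Lipschitz constant at most $\ell^{18}/\rho\leq\ell^{-2}$. So $F$ is bi-Lipschitz, and it is the identity on $B(y,\rho/8)\cup B_*$. Let $W_{-1}=F(W_m)$. We claim that $W_{-1}\subseteq\{\dep\geq2\}$. At points of depth at most $2\ell^{17}$ we have $\chi=1$, and Lemma \ref{lem:geo}(4) applies. All other points move by at most $\ell^{17}$.

Define $\Theta_{-1}$ and $\mathscr R_{-1}$ from $W_{-1}$ as above. Since $W_{-1}\subseteq W_0$, the orthogonality extends to the index $-1$. Since $\Theta_{-1}=0$ on $\{\dep<2\}$, we may replace $\Theta_i$ by $\Theta_i-\Theta_{-1}$ in \eqref{eq:squares}. The Rademacher--Menshov inequality now gives
\[
\sum_i\psi_i(y)^2\leq L(\mathscr R_{-1}-\mathscr R_m).
\]
Finally, $\mathscr R_i$ is the supremum of $(\int gf-f_{B_*})^2/\int_{W_i}|\nabla f|^2$ over non-constant $f\in H^1(W_i)$. Replacing $f\in H^1(W_{-1})$ by $f\circ F\in H^1(W_m)$ preserves the numerator. It multiplies the denominator by at most $1+L/\rho$. Hence
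\[
\mathscr R_{-1}-\mathscr R_m\leq L\rho^{-1}\mathscr R_m\leq L\rho^{1-d}.\qedhere
\]
\end{proof}

\subsection{A maximum principle}
We may assume that $D$ meets $W_m$, and we fix $x\in D\cap W_m$. Let $L_2$ be the power of $\ell$ in Lemma \ref{lem:geo}(2). For a distance $r\leq\diam W_m$, put $\rho=r/(4\ell^2L_2)$. Then $\rho\leq\sigma/20$.

\begin{lemma}\label{lem:max}
Suppose that $\rho\geq\ell^{20}$ and $|x_i-x|\geq r$. Let $A_i$ be the supremum of $|\psi_i|$ over $\{\dep\geq\rho\}\cap B(x,r/2)$, or $0$ if this set is empty. Then
\[
\Big|\int_{D\cap W_{i-1}}\psi_i\Big|\leq A_i+e^{-\ell^2/2}.
\]
\end{lemma}
\begin{proof}
Let $\alpha=1/(2L_2\rho)$, so that $\alpha r/2=\ell^2$. Set
\[
f=(\psi_i-A_i)_+,\qquad w(z)=\big(e^{-\alpha|z-x|}-e^{-\ell^2}\big)_+.
\]
All norms below are in $L^2(W_{i-1})$. The weight $w$ vanishes outside $B(x,r/2)$. Testing \eqref{eq:harmonic} against $w^2f$ gives $\|\nabla(wf)\|=\|f\nabla w\|$. The function $wf$ vanishes on $\{\dep\geq\rho\}$, and $|\nabla w|\leq\alpha(w+e^{-\ell^2})\mathbf 1_{B(x,r/2)}$. By Lemma \ref{lem:geo}(2) and \eqref{eq:crude},
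\[
\|wf\|\leq L_2\rho\|f\nabla w\|\leq\tfrac12\|wf\|+e^{-\ell^2}L\sigma.
\]
Since $w\geq1/2$ on $D$ and $|D|\leq1$, this gives the upper bound. The same argument applies to $-\psi_i$.
\end{proof}

\subsection{Proof of Proposition \ref{prop:jumps}}
By \eqref{eq:count} and \eqref{eq:sup}, the rings within distance $4\ell^{22}L_2$ of $x$ contribute at most $L$. Divide the other rings into $O(\ell)$ dyadic shells $\mathcal S_r=\{i:r\leq|x_i-x|<2r\}$, and let $\rho=r/(4\ell^2L_2)\geq\ell^{20}$. For $i\in\mathcal S_r$, the jump equals $\int_{D\cap W_{i-1}}\psi_i$ by \eqref{eq:dual}.

Let $\Omega=\{\dep\geq\rho/2\}\cap B(x,r)$. The function $\psi_i^2$ is subharmonic there, so $A_i^2\lesssim\rho^{-d}\int_\Omega\psi_i^2$. Since $|\Omega|\leq L\rho^d$, Lemma \ref{lem:deep} gives
\[
\sum_{i\in\mathcal S_r}A_i^2\leq L\Gamma^2\rho^{1-d}.
\]
By Lemma \ref{lem:max}, Cauchy--Schwarz and \eqref{eq:count}, the shell contributes at most
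\[
\big(Lr^{d-1}\big)^{1/2}\big(L\Gamma^2\rho^{1-d}\big)^{1/2}+Lr^{d-1}e^{-\ell^2/2}\leq L\Gamma.
\]
Summing over the shells completes the proof. \qed

\appendix
\section{Technical points about reflecting Brownian motion}
On a bounded Lipschitz domain $W$, normally reflecting Brownian motion is a strong Feller diffusion on $\overline W$. It has a transition density, and its generator is the Neumann Laplacian \cite{BH,FT}. Suppose $v$ is bounded and solves $\Delta v=g$ weakly with Neumann boundary conditions, where $g$ is bounded. Then $v$ is the resolvent of the bounded function $v-g$. Hence $v$ is continuous, and from every starting point,
\begin{equation}\label{eq:dynkin}
v(X(t))-\int_0^tg(X(s))\,ds\quad\text{is a martingale.}
\end{equation}

\begin{lemma}\label{lem:rbm}
Almost surely, every $U(t)$ is a bounded Lipschitz domain, and the position of every ring lies in the open set $U(t-)$.
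\end{lemma}
\begin{proof}
We show by induction that $\partial U(0)$ and the added spheres meet transversally. Assume this so far. At each boundary point, the outward normals of the hypersurfaces through it are linearly independent. So some vector has positive inner product with all of them, and the domain is Lipschitz. The position of the next ring therefore has a density, and it is an interior point.

Let $\Sigma$ be any nonempty intersection of the earlier hypersurfaces. Apply Sard's theorem to the map $(y,\mathbf e)\mapsto y-\e\mathbf e$ on $\Sigma\times\mathbb S^{d-1}$. It shows that for almost every center, the new sphere is transversal to $\Sigma$.
\end{proof}

We also need a local bound whose constant does not depend on the Lipschitz character of the domain. Let $W$ be a union of unit balls. Every $y\in W$ lies in a unit ball inside $W$, so
\[
|f(y)|\lesssim\int_{W\cap B(y,2)}\big(|f(z)|+|\nabla f(z)||y-z|^{1-d}\big)\,dz.
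\]
Young's inequality gives $\|f\|_{L^{2d/(d-1)}(W)}\lesssim\|f\|_{H^1(W)}$. Moser's iteration \cite[Section 8.6]{GT} uses only such a Sobolev inequality. For Neumann solutions, its test functions need not vanish on $\partial W$. Hence, if $\Delta v=g$ weakly in $W\cap B(x,1)$, with Neumann conditions on $\partial W\cap B(x,1)$, then
\begin{equation}\label{eq:moser}
\sup_{W\cap B(x,1/2)}|v|\lesssim\|v\|_{L^2(W\cap B(x,1))}+\|g\|_{L^\infty(W\cap B(x,1))}.
\end{equation}

\section{Proof of Lemma \ref{lem:fpp}}\label{app:fpp}
We combine concentration with rotation invariance, as Howard and Newman \cite{HN} do for a related model. Write $T=T_1$, and assume $\rho$ is large.

\emph{Part (2).} By the Mecke formula, the expected number of paths from $B(0,\rho)$ with $m$ points and weight at most $cm$ is at most $C\rho^d\omega_d^m(cm)^m/m!$. For small $c$, this is at most $C\rho^de^{-m}$. Sum over $m\geq\rho$.

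\emph{Concentration.} Tile $\R^d$ by cubes of side $1/(3d)$. Any two points in touching cubes are at distance less than $1$. Call a Poisson point \emph{cheap} if its weight is at most $\rho^{1/8}$. Let $\mathcal F$ be the event that (2) holds and that every cube meeting $B(0,\rho^2)$ contains a cheap point. Then $\bP(\mathcal F^c)\lesssim\exp(-c\rho^{1/8})$. Fix $x,x'\in B(0,\rho)$. On $\mathcal F$ we have $T(x,x')\lesssim\rho^{9/8}$. So a path of weight at most $T(x,x')+1$ meets $n\lesssim\rho^{9/8}$ cubes.

Take two configurations in $\mathcal F$, and such a path for the first. Suppose they differ in $k$ of its cubes. In the second configuration, repair the path with cheap points from the cubes within distance $1$ of those $k$ cubes. This shows that the second value of $T(x,x')$ exceeds the first by at most $1+Ck\rho^{1/8}$.

Talagrand's convex distance inequality \cite[Theorem 4.1.1]{Ta} implies the following on a product space. Suppose each element of $\mathcal A$ has a set of at most $n$ coordinates in which every element of $\mathcal B$ differs from it at least $k$ times. Then $\bP(\mathcal A)\bP(\mathcal B)\leq e^{-k^2/(4n)}$. We take the cubes meeting $B(0,\rho^2)$ as coordinates, and the rest of space as one more coordinate. For every $u$, we obtain
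\[
\bP\big(\mathcal F,\ T(x,x')\leq u\big)\,\bP\big(\mathcal F,\ T(x,x')\geq u+\rho^{3/4}\big)\leq\exp(-c\rho^{1/8}).
\]
Let $H(s)$ be a median of $T(0,x)$ for $|x|=s$. By rotation invariance, it can be chosen to depend only on $s$. On $\mathcal F$, moving an endpoint by at most $1$ changes $T$ by at most $C\rho^{1/8}$. A union bound over a net shows that, with probability at least $1-C\exp(-c\rho^{1/8})$,
\begin{equation}\label{eq:conc}
|T(x,x')-H(|x-x'|)|\lesssim\rho^{3/4}\qquad\text{for all }x,x'\in B(0,\rho).
\end{equation}

\emph{Linearity.} Let $|x|=s+s'\leq\rho/3$. Concatenating two paths through a cheap point gives $H(s+s')\leq H(s)+H(s')+C\rho^{3/4}$. Conversely, join the points of a nearly optimal path from $0$ to $x$ by segments. Let $z$ be the first point of this curve at distance $s$ from $0$, and let $z'$ be the last at distance $s'$ from $x$. Then $z$ does not come after $z'$, so $T(0,z)+T(z',x)\leq T(0,x)+1$. Using \eqref{eq:conc}, we conclude that
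\[
|H(s+s')-H(s)-H(s')|\lesssim(1+s+s')^{3/4}.
\]
It follows that $\lim_k2^{-k}H(2^ks)$ exists and is within $C(1+s)^{3/4}$ of $H(s)$. The limit is additive and non-negative, hence linear in $s$. Its slope is positive by (2), and we call it $1/\sv$. Now \eqref{eq:conc} gives (1). \qed

\end{document}
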